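\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}
\newcommand{\db}{\overline\partial}
\newcommand{\BM}{H^{\rm BM}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\ori}{or}
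\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Real shifted symplectic forms and $Spin(7)$-manifolds]{Real shifted symplectic forms and Donaldson--Thomas invariants of $Spin(7)$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The real locus of a quasi-projective derived scheme over $\R$ with a $-2$-shifted symplectic form is shown to carry two canonical virtual classes. Their dimensions depend on a signature, and they can be non-zero when the complex virtual dimension is negative. This gives a Donaldson--Thomas theory for compact $Spin(7)$-manifolds with holonomy $SU(4)\rtimes\Z/2$. For Chern characters of Hodge type without strictly semistable sheaves we compactify the moduli space of instantons, extend its gauge-theoretic virtual class to the compactification, and prove deformation invariance.
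\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection*{Background}
Donaldson and Thomas proposed in \cite{DT} to define invariants of compact $Spin(7)$-manifolds by integrating over moduli spaces of instantons. The instanton equation is elliptic, so these spaces have virtual classes. But they are rarely compact, and the analytic compactification of \cite{Tian} does not come with a virtual class.

On a Calabi--Yau $4$-fold there is a way around this. Instantons whose Chern classes are of Hodge type are polystable bundles \cite{Lewis,UY}. The Gieseker compactification is $-2$-shifted symplectic \cite{PTVV}, and this is enough to define a virtual class \cite{BJ,OT}. In \cite{BKSY} Borisov, Katzarkov, Sheshmani and Yau describe the passage from sheaves to instantons by a global distribution, which is Lagrangian for the imaginary part of the symplectic form and negative definite for the real part.

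These constructions start from a symplectic form over $\C$, and hence from a manifold with holonomy contained in $SU(4)$. Our point of departure is that only the second of the two conditions in \cite{BKSY} is needed for a virtual class, and that this condition makes sense over $\R$.

\subsection*{Main results}
Let $M$ be the classical truncation of a derived scheme over $\R$ with a $-2$-shifted symplectic form, and let $\TT$ be the tangent complex. At a real point $x$ the obstruction space $H^1(\TT_x)$ has a non-degenerate real quadratic form. Its dimension jumps, but its signature $\sig$ is locally constant. Our first result is Thm.~\ref{Classes}.

\begin{theo}
If $M$ is quasi-projective, there are canonical local systems $\fo_\pm$ on $M(\R)$ with fiber $\Z$, and canonical classes
\[
[M(\R)]_\pm\in\BM_{d_\pm}(M(\R);\fo_\pm),\qquad d_\pm=\tfrac12(\rk\TT\mp\sig).
\]
\end{theo}

For a stable sheaf $\cG$ on a real Calabi--Yau $4$-fold $X$ we show in Prop.~\ref{Signature} that
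\[
\sig=-\varepsilon(\cG)\int_{X(\R)}\ch(\cG)\sqrt{\td_X},
\]
where $\varepsilon(\cG)$ is $1$ for real sheaves and $-1$ for quaternionic ones.

Suppose now that $X$ has holonomy $SU(4)$ and no real points. The quotient $Z=X/\sigma$ by complex conjugation is a compact torsion-free $Spin(7)$-manifold with holonomy $SU(4)\rtimes\Z/2$, and it has no parallel complex structure. Our main result is Thm.~\ref{MainResult}.

\begin{theo}
Suppose that the K\"ahler class of $X$ is rational. Let $v$ be a real Chern character of Hodge type and of rank $\geq2$, for which every slope semistable sheaf is slope stable. Let $M$ be the Gieseker moduli space. Then the moduli space of $Spin(7)$-instantons of type $v$ on $Z$ is an open subset of the compact space $M(\R)$, and the restriction of $[M(\R)]_+$ to it is the virtual class of the instanton equation. The class $[M(\R)]_+$ is invariant under polarized real deformations of $(X,v)$ that preserve these assumptions.
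\end{theo}

In rank $2$ these are ordinary $SO(3)$-instantons on $Z$. In rank $r$ the structure group is $PU(r)\rtimes\Z/2$.

\subsection*{Applications}
The theorem carries out the proposal of \cite{DT} for a class of $Spin(7)$-manifolds that are not Calabi--Yau. In Example~\ref{Fibration} the classes are non-zero, have arbitrarily large dimension, and live on compactifications of non-compact instanton spaces.

There is also a consequence over $\C$. If either real class is non-zero on one fiber of a real family along which $v$ stays of Hodge type, then $v$ is algebraic on every complex fiber (Cor.~\ref{Hodge}). This is a real counterpart of the criterion in \cite{BKP}. In Example~\ref{Plane} a real class is non-zero although $\rk\TT=-19$.

Two limitations should be stated. We do not reach manifolds whose holonomy is all of $Spin(7)$. We also do not trivialize $\fo_\pm$, so in general the numerical invariants lie in $\Z/2$. Integers require insertions with coefficients in $\fo_\pm$.

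\subsection*{Previous results}
The idea of keeping a definite half of the obstruction space is due to \cite{DT,CL,BJ}, and convexity of the set of such halves is used in \cite{BJ,BKSY}. Working with an isotropic normal cone in place of Darboux charts is due to Oh and Thomas \cite{OT}, who compared the two approaches in \cite{OT2}. Isotropy in families was proved by Park \cite{Park}, and a complex analytic version of \cite{BJ} is given in \cite{Karpov}. In these works the form is the real part of a complex one, so its signature is $0$.

Over $\R$ the positive and negative parts are in general not isomorphic, and there need not be an isotropic half. We use one global chart whose section is isotropic only to leading order. A single comparison statement then gives both independence of choices and agreement with gauge theory. It is close in spirit to Siebert's comparison in Gromov--Witten theory \cite{Siebert}.

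For manifolds with holonomy $SU(4)\rtimes\Z/2$ see \cite{MS}. Instantons on manifolds with full holonomy have been constructed by gluing, e.g.\ in \cite{GPTW}. We know of no earlier construction of virtual classes on compactified instanton spaces when the holonomy is not contained in $SU(4)$.

\subsection*{Contents of the paper}
Section~\ref{SectionCharts} is differential topology: it defines negative distributions and virtual classes of charts, and proves the comparison statement. In Section~\ref{SectionSchemes} we construct charts for real schemes. Section~\ref{SectionSheaves} treats sheaves and computes the signature. Section~\ref{SectionInstantons} deals with gauge theory.

\subsection*{Notation}
For a real quadratic space, $n_\pm$ are the indices of inertia and $\sig=n_+-n_-$. We write $\ori$ for orientation lines, with the usual conventions for determinants of complexes. If $s$ is a section with zero locus $N$, then $f=o(|s|)$ means that for every $\epsilon>0$ each point of $N$ has a neighborhood on which $|f|\leq\epsilon|s|$. Manifolds containing $N$ are shrunk around $N$ without mention.

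\section{Negative distributions}\label{SectionCharts}

\subsection{Quadratic complexes}

\begin{definition}
A \emph{quadratic complex} on a metrizable space $N$ is a complex of real vector bundles
\[
T\overset a\longrightarrow E\overset b\longrightarrow T^*
\]
with a non-degenerate symmetric form $q$ on $E$, such that $b(e)=q(e,a(-))$. For $x\in N$ we put $H^0_x=\ker a_x$ and $H^1_x=\ker b_x/\im a_x$.
\end{definition}

The subspace $\im a_x$ is isotropic and $\ker b_x$ is its orthogonal. Hence $q$ descends to a non-degenerate form on $H^1_x$, and $n_\pm(E_x)=n_\pm(H^1_x)+\rk a_x$. In particular $\sig H^1_x$ and
\begin{equation}\label{Dimension}
d:=\rk T-n_+(E)=\dim H^0_x-n_+(H^1_x)
\end{equation}
are locally constant.

\begin{definition}
A \emph{negative distribution} is a sub-bundle $K\subseteq E$ of rank $n_-(E)$ such that $q$ is negative definite on $K_x\cap\ker b_x$ for every $x$.
\end{definition}

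We do not ask $q$ to be negative on all of $K$. Only the weaker condition can be checked on cohomology, and only it will be available in gauge theory.

\begin{proposition}\label{Negative}
\begin{enumerate}[label=(\roman*)]
\item If $K\subseteq E_x$ is a subspace and $q$ is negative definite on $K\cap\ker b_x$, then $\dim K\leq n_-(E_x)$.
\item Negative distributions exist, and any two are homotopic through negative distributions.
\item For a negative distribution $K$ the map $T_x\to E_x/K_x$ has kernel $H^0_x$. Its cokernel is the quotient of $H^1_x$ by a maximal negative definite subspace.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a metric $h\colon T^*\to T$. For a continuous function $\lambda\geq0$ put $q_\lambda(e)=q(e)-\lambda|b(e)|^2$. As $\im a$ is isotropic, $q_\lambda$ is the pull-back of $q$ by the unipotent automorphism $1-\frac\lambda2ahb$. So $q_\lambda$ has the same indices as $q$.

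By compactness of the unit sphere, $q$ is negative definite on $K_x\cap\ker b_x$ if and only if $q_\lambda$ is negative definite on $K_x$ for large $\lambda$. This is Finsler's lemma, and it proves (i).

Any maximal $q$-negative sub-bundle is a negative distribution. Given two distributions $K_0,K_1$, a partition of unity gives one $\lambda$ for which both are $q_\lambda$-negative. Split $E=E^+\oplus E^-$ into orthogonal definite parts for $q_\lambda$. Then $K_0,K_1$ are graphs of maps $E^-\to E^+$ of norm $<1$. Linear interpolation between these maps proves (ii).

Since $\im a_x\subseteq\ker b_x$ is isotropic, it meets $K_x$ trivially. So the kernel in (iii) is $H^0_x$, and by \eqref{Dimension} the cokernel has dimension $n_+(H^1_x)$. The kernel of the map from $H^1_x$ to this cokernel is the image of $K_x\cap\ker b_x$, which is negative definite. Counting dimensions, this kernel is maximal and the map is onto.
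\end{proof}

The maximal negative subspaces $H^-\subseteq H^1_x$ form a contractible set, so the line
\[
\fo_x=\ori(H^0_x)\otimes\ori(H^1_x/H^-)
\]
is canonical. By (iii) these lines are the fibers of the local system $\ori(T)\otimes\ori(E/K)$. By (ii) the resulting local system $\fo$ does not depend on $K$.

\subsection{Isotropic charts}
A continuous section $u$ of a bundle $F$ over a manifold $V$, with zero locus $N$, has a localized Euler class
\[
e(u)\in\BM_{\dim V-\rk F}(N;\ori(TV)\otimes\ori(F)),
\]
dual to the pull-back of the Thom class. It is unchanged by homotopies that create no new zeros near $N$. If $u=(u_1,u_2)$ with $u_2$ smooth and transverse to zero, then $e(u)=e(u_1|_{\{u_2=0\}})$.

\begin{definition}
An \emph{isotropic chart} $(V,E,q,s)$ consists of a manifold $V$, a smooth bundle $E$ with a non-degenerate symmetric form $q$, and a smooth section $s$ such that $q(s)=o(|s|^2)$.
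\end{definition}

Let $N=s^{-1}(0)$, $T=TV|_N$ and $a=ds|_N$. For $x\in N$ let $C_x\subseteq E_x$ be the set of limits of sequences $\lambda_is(y_i)$ with $y_i\to x$ and $\lambda_i\to+\infty$. By definition $q$ vanishes on $C_x$. Replacing $y_i$ by $y_i+t/\lambda_i$ in local coordinates, we see that $C_x$ is invariant under translation by $a_x(t)$. It follows that $\im a_x$ is isotropic and that $C_x\subseteq\ker b_x$. Thus we have a quadratic complex on $N$, and $C_x\cap K_x=0$ for every negative distribution $K$.

Extend $K$ to a neighborhood of $N$, and let $s_K$ be the image of $s$ in $E/K$. Every limit of $s/|s|$ at $x$ lies in $C_x$. Therefore $|s_K|\geq c|s|$ near $x$ for some $c>0$, and near $N$ the zero locus of $s_K$ is $N$. The same estimate holds uniformly along a homotopy of negative distributions. So by Prop.~\ref{Negative} the following class is independent of $K$.

\begin{definition}
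The \emph{virtual class} of the chart is $[N]=e(s_K)\in\BM_d(N;\fo)$.
\end{definition}

\subsection{Comparison of charts}
Let $\fs$ be a smooth section of a bundle $\fF$ over a manifold $\fB$, and let $D$ be its derivative along the zero locus. We allow $\fs$ to be a Fredholm section of a Hilbert bundle over a separable Hilbert manifold. In that case one chooses a smooth bundle map $\tau\colon\R^k\to\fF$ that is onto $\coker D$ along $\fs^{-1}(0)$. Near $\fs^{-1}(0)$ the equation $\fs(y)=\tau(w)$ defines a finite-dimensional manifold $U\subseteq\fB\times\R^k$, and by definition $e(\fs)=e(w|_U)$. Such $\tau$ exists whenever $\fs^{-1}(0)$ is finite-dimensional and the cokernels have bounded dimension, as will be the case below.

\begin{proposition}\label{Comparison}
Let $(V,E,q,s)$ be an isotropic chart, $\Phi\colon V\to\fB$ a smooth map and $\psi\colon E\to\Phi^*\fF$ a continuous bundle map. Suppose that
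\begin{enumerate}[label=(\roman*)]
\item $\Phi$ maps $N$ homeomorphically onto $\fs^{-1}(0)$, and $\fs\circ\Phi=\psi(s)+o(|s|)$,
\item $d\Phi\colon H^0_x\to\ker D$ is an isomorphism for all $x\in N$,
\item $\psi\colon H^1_x\to\coker D$ is onto, with maximal negative definite kernel, for all $x\in N$.
\end{enumerate}
Then $\Phi_*[N]=e(\fs)$, where the coefficients are identified by (ii) and (iii).
\end{proposition}
Condition (i) implies $\psi a=D\,d\Phi$, so the maps in (ii) and (iii) are defined.

\begin{proof}
First we reduce to finite dimensions. Let $\rho$ be a smooth retraction onto $U$ of a neighborhood of $U$ in $\fB\times\R^k$. The function $w\circ\rho-w$ vanishes on $U$, so it equals $L(\fs-\tau(w))$ for a smooth bundle map $L\colon\fF\to\R^k$. Differentiating along $\fs^{-1}(0)$, we find that $dw\,d\rho=LD$ on $T\fB$ and that $L\tau$ is the identity modulo $dw(TU)$. Hence $d\rho$ and $L$ identify the kernel and cokernel of $D$ with those of $dw|_{TU}$. As $w\circ\rho\circ\Phi=L(\fs\circ\Phi)$, the pair $(\rho\Phi,L\psi)$ satisfies (i)--(iii) for $w|_U$.

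So let $\fB$ be finite-dimensional. Put $W=\Phi^*T\fB$, and define $\widetilde\Phi(y,w)=\exp_{\Phi(y)}(w)$ on the total space of $W$. Along $N$ this is a submersion, with vertical vectors $(t,-d\Phi(t))$. By (ii) the map
\[
j\colon T\longrightarrow E\oplus W,\qquad j(t)=(a(t),-d\Phi(t)),
\]
is injective. Choose a smooth bundle map $r\colon E\oplus W\to TV$ with $rj=1$ along $N$. On the total space of $W$ consider the section
\[
S=\big(\fs\circ\widetilde\Phi,\;r(s,w)\big)\quad\text{of}\quad\widetilde\Phi^*\fF\oplus TV.
\]
We compute $e(S)$ in two ways.

Along $N$ the derivative of $r(s,w)$ is an isomorphism on the vertical vectors. So $\{r(s,w)=0\}$ is a manifold near $N$, and $\widetilde\Phi$ restricts to a local diffeomorphism on it. This restriction is a homeomorphism from $N$ onto $\fs^{-1}(0)$, hence a diffeomorphism between neighborhoods of these sets. Therefore $e(S)=e(\fs)$.

On the other hand, by (i) and Taylor's formula,
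\[
S=\Psi(s,w)+o(|s|+|w|),\qquad\Psi(e,w)=\big(\psi(e)+Dw,\;r(e,w)\big).
\]
We claim that at points of $N$
\begin{equation}\label{Key}
\Psi(e,w)=0,\quad e\in\ker b,\quad q(e)\geq0\qquad\Longrightarrow\qquad(e,w)=0.
\end{equation}
Indeed, $\psi(e)\in\im D$, so (iii) gives $e=a(t)$ for some $t$. Then $w+d\Phi(t)\in\ker D$. By (ii) we can change $t$ by an element of $\ker a$ so that $(e,w)=j(t)$. Applying $r$ gives $t=0$.

Applied to $e\in C_x$, \eqref{Key} gives $|\Psi(s,w)|\geq c(|s|+|w|)$ near each $x\in N$. So the linear homotopy from $S$ to $\Psi(s,w)$ creates no new zeros near $N$. Applied to $e=0$, it shows that $\Psi$ is injective on $W$. Let $F$ be the cokernel of $\Psi|_W$, and let $p\colon E\to F$ be the induced map. By (ii), (iii) and \eqref{Dimension},
\[
\rk F=\rk T-\operatorname{index}D=n_+(E).
\]
By \eqref{Key}, $q$ is negative definite on $\ker p\cap\ker b$. Now Prop.~\ref{Negative}(i) shows that $p$ is onto and that $K=\ker p$ is a negative distribution. In a splitting of the target as $F\oplus W$ we have $\Psi(s,w)=(p(s),w+\ell(s))$ for some bundle map $\ell$. Scaling $\ell$ to zero, we obtain $e(S)=e(s_K)=[N]$.

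On kernels and cokernels of the linearizations these identifications compose to the maps in (ii) and (iii). This gives the statement about coefficients.
\end{proof}

\section{Virtual classes over $\R$}\label{SectionSchemes}

\subsection{Global charts}
Let $M\to B$ be a morphism of quasi-projective schemes over $\R$, with $B$ smooth.

\begin{definition}
A \emph{quadratic obstruction theory} consists of a perfect complex $\TT$ on $M$ of amplitude $[0,2]$, a non-degenerate symmetric form on $\TT[1]$, and an obstruction theory $\phi\colon\TT^\vee\to\tau^{\geq-1}\mathbb L_{M/B}$ in the sense of \cite{BF}. It is \emph{isotropic} if at every complex point $x$ the form vanishes on the image of the intrinsic normal cone in $H^1(\TT_x)$.
\end{definition}

A $-2$-shifted symplectic form over $\R$ gives a quadratic obstruction theory with $B=\operatorname{Spec}\R$. Isotropy is a property of the complexification, and it holds by \cite[Prop.~4.3]{OT}, as a consequence of the Darboux theorem of \cite{BBJ}.

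All real points of $M$ lie in one affine open subscheme. Indeed, if real forms $f_i$ of equal degree cut out $\overline M\setminus M$ in a projective closure $\overline M$, we can take the locus $\sum f_i^2\neq0$. So in this subsection we assume that $M$ and $B$ are affine. Then morphisms out of a bounded complex of bundles in the derived category are chain maps up to homotopy.

\begin{proposition}\label{Presentation}
There are a closed embedding $M\subseteq\A=\A^n\times B$ with ideal $I$, and a representative $T\overset a\to E\overset b\to T^*$ of $\TT$, such that
\begin{enumerate}[label=(\roman*)]
\item $E$ has a non-degenerate symmetric form $q$ with $b=a^*q$, which induces the given form on every $H^1(\TT_x)$,
\item $T=T_{\A/B}|_M$, and $\phi$ is a chain map to $[I/I^2\to\Omega_{\A/B}|_M]$ with $\phi^0=1$ and with $\phi^{-1}\colon E^*\to I/I^2$ surjective.
\end{enumerate}
\end{proposition}
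\begin{proof}
Part (i) is \cite[Prop.~4.1]{OT} over $\C$. We give an argument valid over $\R$. Represent $\TT$ by $P^0\overset\alpha\to P^1\overset\beta\to P^2$, and the form by a chain map, made symmetric by averaging. This map consists of a symmetric form $g$ on $P^1$ and a map $\theta\colon P^0\to P^{2*}$ with $g(\alpha u,y)+\langle\theta u,\beta y\rangle=0$. Non-degeneracy means that $(\alpha,\theta)$ embeds $P^0$, as a sub-bundle, onto the fiberwise radical of the form $g(y,y)+2\langle\xi,\beta y\rangle$ on $P^1\oplus P^{2*}$. Let $E$ be the quotient, and put $T=P^{2*}$ and $a(\xi)=(0,\xi)$. Then $-\theta$, the inclusion of $P^1$ and the identity of $P^2$ give the required quasi-isomorphism.

Choose any embedding $M\subseteq\A$ and represent $\phi$ by a chain map. For a bundle $W$ we may add the acyclic summand $W\to W\oplus W^*\to W^*$ with its hyperbolic form. Any map $W^*\to I/I^2$ gives a null-homotopic extension of $\phi$ to this summand. Taking this map surjective, we make $\phi^0$ surjective. Adding one more summand, on which $\phi=0$, we make $\ker\phi^0$ free. So $T^*=\Omega_{\A/B}|_M\oplus\cO^m$.

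Now replace $\A$ by $\A\times\A^m$, with $M$ embedded over the origin of $\A^m$. The new conormal sheaf is $I/I^2\oplus\cO^m$. Replace $\phi^0$ by the identity and $\phi^{-1}$ by $(\phi^{-1},\mathrm{pr}_2\circ a^*)$. This represents the same morphism. Since $h^0(\phi)$ is bijective and $h^{-1}(\phi)$ is onto, the new $\phi^{-1}$ is onto.
\end{proof}

We call such data a \emph{presentation}. It gives a chart as follows. Write $E$ as the image of an idempotent on $\cO_M^k$, and lift $\phi^{-1}\in E\otimes I/I^2$ to a vector $\tilde s\in I^{\oplus k}$. The entries of $\tilde s$ generate $I$ near $M$, and $d\tilde s=a$ on $M$. Extend $E$ and $q$ from $N=M(\R)$ to a smooth sub-bundle of $V\times\R^k$ with a smooth form, where $V$ is a neighborhood of $N$ in $\A(\R)$. Let $s$ be the orthogonal projection of $\tilde s$ to $E$.

A polynomial lift of the idempotent fixes $\tilde s$ modulo $I^2$. Hence
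\begin{equation}\label{SameIdeal}
s=(1+R)\tilde s,
\end{equation}
where $R$ is a smooth matrix vanishing on $N$. In particular $s$ and $I$ generate the same ideal of smooth functions. Every limit of $\lambda_i\tilde s(y_i)$ satisfies the homogeneous equations of the normal cone $C_{M/\A}\subseteq E$. So if the obstruction theory is isotropic, then $(V,E,q,s)$ is an isotropic chart.

\subsection{Independence of choices and deformation invariance}

\begin{theorem}\label{Classes}
Let $M$ be a quasi-projective scheme over $\R$ with an isotropic quadratic obstruction theory. The local system $\fo_+$ and the virtual class
\[
[M(\R)]_+\in\BM_{d_+}(M(\R);\fo_+),\qquad d_+=\tfrac12(\rk\TT-\sig),
\]
of the chart above do not depend on any choices. Replacing $q$ by $-q$ gives a second class $[M(\R)]_-$, of dimension $d_-=\frac12(\rk\TT+\sig)$.
\end{theorem}
\begin{proof}
The dimension is given by \eqref{Dimension}, since $\rk\TT=2\dim H^0_x-\dim H^1_x$.

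Shrinking the affine neighborhood of $M(\R)$ amounts to replacing $\A$ by an affine open subset containing $M(\R)$, and this does not change the chart. So take two presentations over the same affine $M$, allowing such open subsets as ambient spaces, and mark the second with primes. The identity of $M$ extends to a regular map $\Phi$ from a neighborhood of $M$ in $\A$ to $\A'$. The identity of $\TT$ is represented by a chain map $(\psi_0,\psi_1,\psi_2)$ between the two complexes.

The chain maps $\phi\circ\psi^*$ and $\Phi^*\circ\phi'$ differ by a homotopy $T'^*\to I/I^2$. This lifts to $E^*$, because $\phi^{-1}$ is onto. Changing $\psi$ by the lifted homotopy we make the two maps equal. Then $\psi_0=d\Phi$ and $\tilde s'\circ\Phi\equiv\psi_1(\tilde s)$ modulo $I^2$. By \eqref{SameIdeal},
\[
s'\circ\Phi=\psi_1(s)+o(|s|).
\]
The map $\psi$ induces the identity on $H^0(\TT_x)$ and $H^1(\TT_x)$. Choose a smooth maximal negative sub-bundle $K'\subseteq E'$. By Prop.~\ref{Negative}(iii) we can apply Prop.~\ref{Comparison} to $\fs=s'_{K'}$, and the two classes agree.
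\end{proof}

\begin{proposition}\label{Deformation}
Let $M\to B$ be proper, with an isotropic quadratic obstruction theory.
\begin{enumerate}[label=(\roman*)]
\item For a semi-algebraic path $\gamma\colon[0,1]\to B(\R)$, the local systems $\fo_\pm$ of the fibers form local systems on $N_\gamma=[0,1]\times_{B(\R)}M(\R)$. The classes of the two end fibers have the same image in the homology of $N_\gamma$.
\item If $B$ is geometrically connected and one of the classes $[M_b(\R)]_\pm$ is non-zero for some $b\in B(\R)$, then $M(\C)\to B(\C)$ is surjective.
\end{enumerate}
\end{proposition}
\begin{proof}
A presentation over $B$ restricts to a presentation of each fiber. The chart is isotropic on the total space. So for a maximal negative sub-bundle $K$ the section $s_K$ vanishes exactly on $M(\R)$, in a neighborhood of it in $\R^n\times B(\R)$. Pull $s_K$ back to an open subset of $\R^n\times[0,1]$. Its zero locus $N_\gamma$ is compact, and its Euler class is a homology between the two ends. This proves (i).

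In (ii) the image of $M$ is Zariski closed. If it is not all of $B$, its real points are nowhere dense in $B(\R)$, and there is a path starting at $b$ which leaves the image at once. Then $N_\gamma=M_b(\R)$ and the other end fiber is empty. By (i) both classes vanish.
\end{proof}

\begin{remark}
A complex $-2$-shifted symplectic scheme becomes a real one by Weil restriction, with the real part of the form. Then $\sig=0$, and the degree $1$ part of a strictly negative Lagrangian distribution of \cite{BKSY} is a negative distribution in our sense. On a Darboux chart, $s_K$ is the section used in \cite{BJ}.
\end{remark}

\section{Sheaves on real Calabi--Yau $4$-folds}\label{SectionSheaves}

\subsection{The obstruction theory}
Let $X$ be a smooth, projective, geometrically connected $4$-fold over $\R$, with an ample class $H$ and a nowhere vanishing $4$-form $\Omega$. We also write $X$ for the complex manifold, and $\sigma$ for complex conjugation. The form $\Omega$ orients $X(\R)$.

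Call a Chern character $v$ \emph{real} if $\sigma^*v_k=(-1)^kv_k$. Suppose that all Gieseker semistable sheaves of class $v$ are stable. Their moduli space $M$ is a projective scheme over $\R$. Its real points are the stable sheaves $\cG$ with $\sigma^*\overline\cG\cong\cG$. Such a sheaf has an antilinear lift of $\sigma$ with square $\varepsilon(\cG)=\pm1$.

The Atiyah class and Serre duality give a quadratic obstruction theory with
\[
\TT=\big(\tau^{[1,3]}R\mathcal Hom_\pi(\cG,\cG)\big)[1],
\]
where $\cG$ is now the twisted universal sheaf; see \cite{HT} and \cite[\S4]{OT}. These constructions are defined over $\R$. At a real point $H^1(\TT_x)=\Ext^2(\cG,\cG)^\sigma$. We scale the form by a real constant so that
\begin{equation}\label{Serre}
q(\alpha)=-\int_X\tr(\alpha\wedge\alpha)\wedge\Omega.
\end{equation}

A \emph{real deformation of $(X,v)$} is a family of such $(X,H,\Omega)$ over a smooth geometrically connected quasi-projective real variety $B$, together with a flat real extension of $v$ over $B(\C)$. We require $v$ to be of Hodge type and to have no strictly semistable sheaves on every fiber.

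For such a family the relative obstruction theory is isotropic. Indeed, by \cite[Thm.~B and Thm.~D]{Park} the complexified relative moduli space, with its symplectic form, is \'etale locally the zero locus of a section $s$ of an orthogonal bundle over a smooth $B$-scheme. The function $q(s)$ is a constant multiple of $\int v_2\wedge\Omega$, which is zero. So Thm.~\ref{Classes} and Prop.~\ref{Deformation} apply.

\begin{corollary}\label{Hodge}
If $[M(\R)]_+\neq0$ or $[M(\R)]_-\neq0$, then every complex fiber of every real deformation of $(X,v)$ carries a stable sheaf with Chern character $v$. In particular $v$ is algebraic there.
\end{corollary}

\subsection{The signature}
Give $X$ the Ricci-flat metric in the class $H$. By uniqueness it is $\sigma$-invariant. We recall some linear theory from \cite{DT,CL}. For a Hermitian bundle $P$ there is a pointwise orthogonal splitting
\[
\Omega^{0,2}(\End P)=\Omega_+\oplus\Omega_-,\qquad\Omega_-=i\Omega_+,
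\]
such that $\operatorname{Re}q(\alpha)=\|\alpha_+\|^2-\|\alpha_-\|^2$ for suitably scaled norms.

If $P$ is holomorphic, the splitting preserves harmonic forms, so $H^{0,2}=H_+\oplus H_-$. By Stokes' theorem $q(\db\alpha)=0$, hence $(\db\alpha)_+=0$ implies $\db\alpha=0$. A co-closed form in $\Omega_+$ is harmonic. Therefore the real elliptic operator
\begin{equation}\label{Dirac}
(\db^*,\db_+)\colon\Omega^{0,1}(\End P)\longrightarrow\Omega^{0,0}(\End P)\oplus\Omega_+
\end{equation}
has kernel $H^{0,1}$ and cokernel $H^{0,0}\oplus H_+$. Its symbol is that of the Dirac operator twisted by $\mathfrak u(P)$.

\begin{proposition}\label{Signature}
The signature of $q$ on $\Ext^2(\cG,\cG)^\sigma$ is
\[
-\varepsilon(\cG)\int_{X(\R)}\ch(\cG)\sqrt{\td_X}.
\]
Consequently
\[
d_\pm=1-\frac12\chi(v,v)\pm\frac\varepsilon2\int_{X(\R)}v\sqrt{\td_X}.
\]
\end{proposition}
\begin{proof}
Using the surjections $H^0(\cG(n))\otimes\cO(-n)\to\cG$ repeatedly, we find a finite resolution $P^\bullet$ of $\cG$ by bundles with lifts of $\sigma$ of square $\varepsilon$. Consider the spectral sequence from $\bigoplus H^*(\mathcal Hom(P^i,P^j))^\sigma$ to $\Ext^*(\cG,\cG)^\sigma$. It is compatible with the Serre pairing. In total degree $2$ each page is the reduction of the previous one by an isotropic subspace, so as in \cite{CHS} the signature can be computed on the first page. There the terms with $i\neq j$ form hyperbolic pairs, and the term with $i=j$ has the sign $(-1)^i$. Thus it is enough to prove the formula for a bundle $P$, not necessarily stable.

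Choose an invariant Hermitian metric on $P$. The involution is antilinear on $H^{0,0}$ and $H^{0,1}$, so it has trace $0$ on them. Multiplication by $i$ identifies the anti-invariant part of $H_+$ with $H_-^\sigma$. Hence the trace on $H_+$ is $\dim H_+^\sigma-\dim H_-^\sigma=\sig$, and the Lefschetz number of \eqref{Dirac} is $-\sig$.

We compute this number by the equivariant index theorem \cite{AS}. The normal bundle of $X(\R)$ is isomorphic to its tangent bundle, whose Pontryagin roots we denote by $x_1,x_2$. Along $X(\R)$ the difference of the two eigenbundles of $\sigma$ on $\mathfrak u(P)\otimes\C$ is $\varepsilon(\Lambda^2P-\operatorname{Sym}^2P)$. Its Chern character is $-\varepsilon(\rk P+4\ch_2P)$, since $c_1(P)$ is torsion there. Therefore
\[
\sig=\kappa\,\varepsilon\int_{X(\R)}\frac{(\rk P+4\ch_2P)\,\widehat A(X(\R))}{4\cosh\frac{x_1}2\cosh\frac{x_2}2}
=\kappa\,\varepsilon\int_{X(\R)}\Big(\ch_2P-\frac{\rk P}{24}\,p_1\Big).
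\]
The sign $\kappa$ is universal, because the $SU(4)$-structure, the involution and the orientation have the same linear model at all fixed points. Since $p_1(X(\R))=-c_2(X)|_{X(\R)}$, the integrand is the degree $4$ part of $\ch(P)\sqrt{\td_X}$.

To find $\kappa$ take a K3 surface $S$, and let $X=S\times\overline S$, with $\sigma$ exchanging the factors. Let $\Omega=\theta_1\wedge\theta_2$, where $\theta_1$ is a holomorphic $2$-form on $S$ and $\theta_2=\sigma^*\overline\theta_1$. Then $H^2(\cO_X)^\sigma$ consists of the forms $\lambda\overline\theta_1+\overline\lambda\,\overline\theta_2$, and \eqref{Serre} is negative definite on it. So $\sig=-2$ for $P=\cO_X$. The real locus is $S$ with its complex orientation, and $\int_Sc_2(X)/24=2$. Hence $\kappa=-1$.
\end{proof}

\begin{example}\label{Plane}
The three quintics
\[
f_0=\prod_{i=0}^4(x-iz),\quad f_1=\prod_{j=0}^4(y-jz),\quad f_2=\prod_{k=2}^6\big(x+y-(k+\tfrac12)z\big)
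\]
have no common zero in $\PP^2(\C)$. Here $i,j,k$ are integer indices. So a general real sextic $X=\{u_0f_0+u_1f_1+u_2f_2+g=0\}$, with $g\in(u_0,u_1,u_2)^2$, is smooth. It contains the plane $\Pi=\{u=0\}$, with normal bundle $\nu=\ker(\cO(1)^3\to\cO(6))$. We have $\Ext^1(\cO_\Pi,\cO_\Pi)=H^0(\nu)=0$, while $\Ext^2(\cO_\Pi,\cO_\Pi)=H^1(\nu)$ has dimension $19$.

The plane meets $X(\R)$ cleanly along $\R\PP^2$. The excess bundle is $\nu(\R)$, which pulls back to $f^*TS^2$ on the double cover, where $f\colon S^2\to S^2$ is the normalized map $(f_0,f_1,f_2)$. Hence $\Pi\cdot X(\R)=\pm\deg f$. Counting preimages of $(0,0,1)$ gives
\[
\pm\deg f=\sum_{0\leq i,j\leq4}(-1)^{i+j}\operatorname{sign}f_2(i,j,1)=-(2+4+5+4+3+1)=-19.
\]
By Prop.~\ref{Signature} the obstruction space is definite. So on the component $\{\cO_\Pi\}$ one of the two real classes is the class of a point, although $\rk\TT=-19$.

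Planes are semiregular, so Cor.~\ref{Hodge} gives nothing new in this example. Its purpose is to show that the real classes are not reductions of the complex one. The choice of $f$ follows Khovanskii's examples of vector fields of maximal index \cite{Kh}.
\end{example}

\section{$Spin(7)$-instantons}\label{SectionInstantons}

From now on $X$ has holonomy $SU(4)$ and $X(\R)=\emptyset$. Thus $X$ is simply connected and $H^i(\cO_X)=0$ for $0<i<4$. Let $\omega$ be the K\"ahler form, and scale $\Omega$ to have the standard norm. Since $\sigma^*\omega=-\omega$ and $\sigma^*\Omega=\overline\Omega$, the Cayley form $\frac12\omega^2+\operatorname{Re}\Omega$ descends to $Z=X/\sigma$.

Fix a real Chern character $v$ of Hodge type and of rank $r\geq2$, such that every slope semistable sheaf of class $v$ is slope stable.

\subsection{Instantons and stable bundles}
Let $\Z/2$ act on $PU(r)$ by complex conjugation. An \emph{instanton of type $v$} is a $Spin(7)$-instanton on a $PU(r)\rtimes\Z/2$-bundle $Q\to Z$ with $Q/PU(r)=X$, such that $Q\to X$ is the projectivization of a Hermitian bundle $P$ with $\ch P=v$. We write $\mathcal I(v)$ for the space of these, up to isomorphisms covering the identity of $X$. For $r=2$ the group is $SO(3)\times\Z/2$, so we are dealing with $SO(3)$-instantons on $Z$.

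Let $\fB$ be the Hilbert manifold of gauge classes of irreducible $PU(r)$-connections on $X$, in a high Sobolev norm, taken over all such $P$. As $X$ is simply connected, these connections have trivial stabilizers. So a connection whose class is fixed by $\sigma$ is preserved by a unique antilinear lift of $\sigma$, and this lift is an involution. It follows that $\fB^\sigma$ is the space of connections on the bundles $Q\to Z$ that are irreducible on $X$.

On $X$ the instanton equation reads
\[
\Lambda F=0,\qquad F^{0,2}_+=0,
\]
where $F$ is the trace-free curvature. By Chern--Weil theory $q(F^{0,2})$ is a multiple of $\int\ch_2(\End P)\wedge\Omega$, which is $0$. So $F_+^{0,2}=0$ implies $F^{0,2}=0$, as observed in \cite{Lewis}. An instanton therefore defines a polystable bundle, which is stable by our assumption.

The Kobayashi--Hitchin correspondence \cite{UY,LT,Miyajima} is a homeomorphism from the instantons in $\fB$ to the locally free sheaves in $M(\C)$, and it commutes with $\sigma$. Taking fixed points, we identify $\mathcal I(v)$ with the open set $N^\circ\subseteq M(\R)$ of locally free sheaves.

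The instanton equation is a Fredholm section over $\fB^\sigma$. Its Euler class is the \emph{gauge-theoretic virtual class} of $\mathcal I(v)$.

\subsection{Comparison of the virtual classes}

\begin{proposition}\label{Gauge}
The gauge-theoretic virtual class of $\mathcal I(v)$ is the restriction of $[M(\R)]_+$ to $N^\circ$.
\end{proposition}
\begin{proof}
All forms below take values in trace-free endomorphisms. Near the instantons the equation $\Lambda F=0$ is transverse, and it cuts out a submanifold $\fD\subseteq\fB$. At an instanton the tangent space of $\fD$ is $\ker\db^*\subseteq\Omega^{0,1}$. By the implicit function theorem any $\db$-operator close to a stable one, integrable or not, is moved into $\fD$ by a complex gauge transformation. This defines a smooth map to $\fD$, locally constant along complex gauge orbits \cite[Ch.~4]{LT}.

The gauge-theoretic class is $e(\fs)$, where $\fs=F^{0,2}_+$ is viewed as a section of $\Omega_+^\sigma$ over $\fD^\sigma$. By the description of \eqref{Dirac},
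\begin{equation}\label{KerCoker}
\ker D=(H^{0,1})^\sigma,\qquad\coker D=H_+^\sigma.
\end{equation}
Take a presentation of $M$, and restrict its chart $(V,E,q,s)$ to an open set with zero locus $N^\circ$. We will construct $\Phi$ and $\psi$ as in Prop.~\ref{Comparison}.

\smallskip
\emph{Local families.} Let $x\in N^\circ$. The analytic germ of $M$ at $x$, with its scheme structure, is the Kuranishi space of the bundle \cite{Miyajima}. So on a small polydisc around $x$ in $\A(\C)$ there is a holomorphic map $z\mapsto\alpha(z)\in\Omega^{0,1}$ such that $\db_z=\db+\alpha(z)$ gives the universal bundle over $M$. In particular
\[
F(z):=\db\alpha(z)+\alpha(z)\wedge\alpha(z)\equiv0\mod I.
\]
Differentiating in $z$, we have $dF=\db_z\,d\alpha$.

Over the germ of $M$ the relative Dolbeault complex, shifted by $1$, represents $\TT$. Since $T\to E\to T^*$ is a complex of free modules over this germ, there is a chain map $(\psi_0,\psi_1,\psi_2)$ from it to the Dolbeault complex, inducing the Dolbeault isomorphisms on all fibers. The isomorphism $\coker a^*\cong\Omega_M$ is given by the Kodaira--Spencer class, which is represented by $d\alpha$. So, up to an overall sign of $\psi$, the maps $\psi_0$ and $d\alpha$ define the same class in Dolbeault cohomology with coefficients in $\Omega_M$. This means that
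\[
\psi_0-d\alpha=\db_z\eta+h\,a
\]
for some $\eta\colon T\to\Omega^{0,0}$ and $h\colon E\to\Omega^{0,1}$. Replace $\psi_1$ by $\psi_1-\db_zh$. This does not change the maps on cohomology, and now $\psi_1a=\db_z\,d\alpha=dF$ on $M$.

\smallskip
\emph{The leading term of the curvature.} Lift $\psi_1$ to a holomorphic family of maps $\C^k\to\Omega^{0,2}$ on the polydisc, and put $G=F-\psi_1(\tilde s)$. Both $G$ and $dG$ vanish modulo $I$. We claim that
\begin{equation}\label{Leading}
F=\psi_1(\tilde s)+o(|\tilde s|).
\end{equation}
Write $G=g(\tilde s)$, with $g$ a holomorphic family of linear maps. It is enough to show that $g_y(c)=0$ for every limit $c$ of $\tilde s/|\tilde s|$ at a point $y\in M$.

The direction of $c$ is a point of the blow-up of $I$. So there is a holomorphic arc $z(t)$ with $z(0)=y$ and $\tilde s(z(t))=t^mc'+O(t^{m+1})$, where $c'$ is a non-zero multiple of $c$. Along this arc $I$ becomes $(t^m)$. Hence $dG/dt$ is divisible by $t^m$. As $G(y)=0$, the function $G$ is divisible by $t^{m+1}$. Thus $g_y(c')=0$, which proves \eqref{Leading}. (Differentiating along an arc in this way is the idea behind the $T^1$-lifting method of Ran and Kawamata.)

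\smallskip
\emph{Gluing.} Moving $\db_z$ into $\fD$ and restricting to real $z$, we obtain a smooth map $\Phi_x$ from a neighborhood of $x$ in $V$ to $\fD$. Complex gauge transformations act on $F^{0,2}$ by conjugation. So by \eqref{Leading} and \eqref{SameIdeal} there is a continuous bundle map $\psi_x$ such that
\begin{equation}\label{Local}
F^{0,2}\circ\Phi_x=\psi_x(s)+o(|s|).
\end{equation}
At each real point $y$ of $M$ it sends $\ker b_y$ to closed forms, and it induces the Dolbeault map $H^1_y\to H^{0,2}$.

Call two maps \emph{congruent} if near each point of $N^\circ$ their difference, in local coordinates, is $h(s)$ for a smooth bundle map $h$. Any two of our local families are related, modulo $I$, by a holomorphic family of complex gauge transformations. Hence the maps $\Phi_x$ are pairwise congruent. The conjugate of a local family is again a local family, so $\sigma\circ\Phi_x$ is congruent to $\Phi_x$.

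In coordinates in which $\sigma$ is linear, this says that the anti-invariant component of $\Phi_x$ has the form $h(s)$. Therefore composing $\Phi_x$ with a retraction onto $\fD^\sigma$ does not change its congruence class. Embed $\fD^\sigma$ in a Hilbert space, combine the retracted maps by a partition of unity, and retract to $\fD^\sigma$ once more. We get a smooth map $\Phi\colon V\to\fD^\sigma$ congruent to every $\Phi_x$.

Replacing $\Phi_x$ by a congruent map changes $\psi_x$ in \eqref{Local} by a term $\db\circ h$, which does not affect cohomology. So \eqref{Local} holds locally for $\Phi$. Combine the resulting maps $\psi_x$ by a partition of unity, average over $\sigma$, and project to $\Omega_+$. This gives $\psi$ with $\fs\circ\Phi=\psi(s)+o(|s|)$.

On $N^\circ$ the map $\Phi$ is the Kobayashi--Hitchin homeomorphism, so condition (i) of Prop.~\ref{Comparison} holds. On $H^0_x$ its derivative is the Kodaira--Spencer isomorphism, which with \eqref{KerCoker} gives (ii). Finally $H^1_x=H_+^\sigma\oplus H_-^\sigma$, and $\psi$ induces the projection to $H_+^\sigma$. The kernel $H_-^\sigma$ is maximal negative definite, which is (iii).
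\end{proof}

\begin{theorem}\label{MainResult}
Let $X$ be a polarized real Calabi--Yau $4$-fold with holonomy $SU(4)$ and no real points, and let $Z=X/\sigma$ be the associated $Spin(7)$-manifold. Let $v$ be a real Chern character of Hodge type and of rank $\geq2$, for which every slope semistable sheaf is slope stable. Then
\begin{enumerate}[label=(\roman*)]
\item the space $\mathcal I(v)$ of instantons on $Z$ is an open subset of the compact real algebraic set $M(\R)$,
\item the canonical class $[M(\R)]_+\in H_d(M(\R);\fo_+)$, where $d=1-\frac12\chi(v,v)$, restricts to the gauge-theoretic virtual class of $\mathcal I(v)$,
\item this class is invariant under real deformations of $(X,v)$, in the sense of Prop.~\ref{Deformation}(i).
\end{enumerate}
\end{theorem}
\begin{proof}
Part (i) was shown above. In (ii) the dimension is given by Prop.~\ref{Signature}, since $X(\R)=\emptyset$, and the restriction by Prop.~\ref{Gauge}. Part (iii) is Prop.~\ref{Deformation}, applied to the relative Gieseker moduli space.
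\end{proof}

Any cohomology class on the real locus of the relative moduli space, with coefficients in $\fo_+$ or $\Z/2$, therefore gives a locally constant function on $B(\R)$. Polynomials in the Stiefel--Whitney classes of the real complexes $R\mathcal Hom_\pi(\cG,\cG(n))$ are examples. These numbers are the Donaldson--Thomas invariants of $Z$. The class $[M(\R)]_-$ plays the same role for the Cayley form $\frac12\omega^2-\operatorname{Re}\Omega$.

\begin{example}\label{Fibration}
Give $\PP^2$ its standard real structure and $\PP^3$ its real structure without points. A general real hypersurface $X\subset\PP^2\times\PP^3$ of bidegree $(3,4)$ satisfies our assumptions. The projection $\pi\colon X\to\PP^2$ is flat, with $R^1\pi_*\cO=0$ and $R^2\pi_*\cO=K_{\PP^2}$. Let $h_1,h_2$ be the hyperplane classes, and take $H$ proportional to $H_k=kh_1+h_2$. Then $h_1H_k^3=3+12k$ and $h_2H_k^3=9k+12k^2$.

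Let $M_n$ be the smooth projective moduli space of stable sheaves $\mathcal F$ on $\PP^2$ of rank $2$ with $c_1=-1$ and $c_2=n$. It has dimension $4n-4$. Put $v=\pi^*\ch\mathcal F$. The degree of $v$ is odd, so there are no strictly slope semistable sheaves.

For large $k$ all the sheaves $\pi^*\mathcal F$ are stable. Indeed, consider a non-zero map $\cO(l,-m)\to\pi^*\mathcal F^{\vee\vee}$. Restricting to a general fiber gives $m\geq0$. If $m=0$, then $l\leq-1$. If $m>0$, the ideal sequence of $X$ and Serre vanishing on $\PP^2$ bound $l$ from above, uniformly in $m$ and $\mathcal F$. The degree of $\cO(l,-m)$ is then at most $-12k^2+O(k)$.

Next, $\Ext^1(\pi^*\mathcal F,\pi^*\mathcal F)=\Ext^1(\mathcal F,\mathcal F)$. The group $\Ext^2(\pi^*\mathcal F,\pi^*\mathcal F)$ vanishes, because both $\Ext^2(\mathcal F,\mathcal F)$ and $\Hom(\mathcal F,\mathcal F\otimes K_{\PP^2})$ do. So $M_n$ is open and closed in $M$, and on $M_n(\R)$ the class $[M(\R)]_+$ is the fundamental class of a closed manifold of dimension $4n-4$.

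For $n\geq2$ this manifold contains the kernels of real surjections from $\Omega_{\PP^2}(1)$ onto $n-1$ real points. These sheaves are not locally free, and they are limits of real bundles. Thus $Z$ carries non-compact spaces of $SO(3)$-instantons of arbitrarily large dimension, whose compactifications have non-zero virtual classes.
\end{example}

\end{document}
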